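\documentclass[12pt]{amsart}
\usepackage[text={425pt,650pt},centering]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent- {\em Step #1.}}

\begin{document}

\title[Bounded solutions in a half-space]{On bounded solutions in a half-space:\\ a De Giorgi-type result in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for all $d\ge2$, all $s\in(0,1]$, and all locally Lipschitz $f$, a bounded nonnegative solution of
\[
(-\Delta)^s u=f(u)\quad\mbox{in }\R^d\cap\{x_d>0\},\qquad u=0\quad\mbox{in }\{x_d\le0\}
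\]
is a function of $x_d$ alone. For $s=1$ this settles a conjecture made by Berestycki, Caffarelli, and Nirenberg in 1997. For $s=1/2$ it gives the corresponding statement for boundary reactions.

The usual approach to this problem requires a classification of stable solutions in $\R^{d-1}$, which fails in high dimension. Our proof does not use stability. It rests on a maximum principle for the horizontal distance between the level sets of $u$ and those of its limit as $x_d\to+\infty$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{De Giorgi conjecture and general nonlinearities}
De Giorgi conjectured in 1978 that bounded solutions of $-\Delta u=u-u^3$ in $\R^d$ which increase in $x_d$ are one-dimensional (1D) when $d\le8$. Savin \cite{Savin} proved this when $u\to\pm1$ as $x_d\to\pm\infty$, and there are counterexamples for $d\ge9$ \cite{dPKW}.

Without Savin's assumption, one has to understand the limits of $u$ as $x_d\to\pm\infty$, which are stable solutions in $\R^{d-1}$. For the Allen-Cahn equation, stable solutions were recently classified in $\R^3$ \cite{CFFFS,LLW}, and up to $\R^7$ in the preprint \cite{OAI}. For a general nonlinearity much less is known. A notable exception is the theorem of Figalli and Serra \cite{FS}: bounded stable solutions of $(-\Delta)^{1/2}u=f(u)$ in $\R^3$ are 1D, with no structural condition on $f$.

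\subsection{The conjecture of Berestycki, Caffarelli, and Nirenberg}
The question of De Giorgi has a counterpart in the half-space $\R^d_+:=\{x_d>0\}$. It was raised in \cite{BCN3}, and it restricts neither the dimension nor the nonlinearity.

\begin{conjecture}\label{conj}
Let $f$ be Lipschitz, and let $u$ be a bounded solution of
\[
-\Delta u=f(u),\quad u>0\quad\mbox{in }\R^d_+,\qquad u=0\quad\mbox{on }\partial\R^d_+.
\]
Then $f(\sup u)=0$, and $u$ depends only on $x_d$.
\end{conjecture}

The second assertion follows from the first by \cite{BCN1}; see also the earlier papers \cite{Ang,ClS}.

\subsection{Non-local diffusion and boundary reactions}
We study this question for the family of problems
\begin{equation}\label{eq}
(-\Delta)^su=f(u)\quad\mbox{in }\R^d_+,\qquad u=0\quad\mbox{in }\R^d\setminus\R^d_+,
\end{equation}
where $s\in(0,1]$ and $(-\Delta)^s$ has symbol $|\xi|^{2s}$. When $s=1/2$, the harmonic extension $U$ of $u$ to $\R^{d+1}_+$ vanishes on one half of the boundary and satisfies the reaction condition $\partial_\nu U=f(U)$ on the other half.

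Solutions are always understood to be continuous in $\R^d$ and classical in the open set where the equation holds.

\subsection{Half-space solutions vs. stable solutions}
Bounded positive solutions of \eqref{eq} increase in $x_d$ (see Theorem \ref{known} and Lemma \ref{lem:mono} below). Hence
\begin{equation}\label{limit}
v(x'):=\lim_{t\to+\infty}u(x',t)
\end{equation}
is a bounded stable solution in $\R^{d-1}$, and the conjecture amounts to saying that $v$ is constant. This reduction goes back to Dancer \cite{Dancer}. For instance, if $s=1/2$ and $d=4$, then $v$ is 1D by \cite{FS}.

However, there are bounded stable solutions which are not 1D. They exist in $\R^8$ for the Allen-Cahn equation \cite{PW}, and in high dimension for $f(u)=u^p$ with $p$ large, in the local as well as in the fractional case (see \cite{DDW}). So stability of $v$ cannot by itself prove Conjecture \ref{conj}.

\subsection{Results on the half-space conjecture}
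Conjecture \ref{conj} was proved in \cite{BCN3} for $d=2$, and for $d=3$ when $f\in C^1$ and $f(0)\ge0$. For nonnegative $f$, Farina and Valdinoci \cite{FV} reached $d\le5$. Dupaigne and Farina \cite{DF} then reached $d\le 11$, using the estimates for stable solutions in \cite{CFRS}. Chen, Lin, and Zou \cite{CLZ} treated a class of convex nonlinearities, including $u^p$, in every dimension; see also \cite{DSS}. The case $f(0)<0$, where nonnegative periodic solutions can occur, was studied in \cite{FaS,CEG}.

For $s<1$, Liouville theorems for particular nonlinearities are in \cite{FW,QX}. Monotonicity was established in \cite{BDGQ1,BGQ}, and 1D symmetry under the hypothesis $f(\sup u)=0$ in \cite{BDGQ2}. To our knowledge, for a general $f$ the conjecture was open in every dimension $d\ge4$.

\subsection{Results of the paper}
We prove the conjecture in full, for all orders $s$.

\begin{theorem}\label{thm}
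Let $d\ge2$, $s\in(0,1]$, and let $f:[0,\infty)\to\R$ be locally Lipschitz. Then every bounded nonnegative solution $u$ of \eqref{eq} depends only on $x_d$. If $u>0$ in $\R^d_+$, then $u$ is increasing in $x_d$ and $f(\sup u)=0$.
\end{theorem}

\begin{corollary}\label{cor}
Conjecture \ref{conj} is true in every dimension. Moreover, if $f$ has no zero in $(0,\infty)$, then \eqref{eq} has no bounded positive solution, for any $d\ge2$ and $s\in(0,1]$.
\end{corollary}

The core of the proof is the following rigidity statement, which involves no boundary condition.

\begin{proposition}\label{prop}
Let $d\ge 2$, $s\in(0,1]$, and let $f:\R\to\R$ be Lipschitz. Let $u:\R^d\to\R$ be bounded and nondecreasing in $x_d$, with $(-\Delta)^su=f(u)$ in $\R^d_+$, and let $v$ be given by \eqref{limit}. Assume that, for some constant $C_0$,
\begin{equation}\label{gap}
|\nabla v(x')|\le C_0\big(v(x')-u(x',1)\big)\qquad\mbox{for all }x'\in\R^{d-1}.
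\end{equation}
Then $v$ is constant.
\end{proposition}

The proposition also applies to monotone solutions in the whole space. Since $\nabla v$ is bounded, it shows that the upper limit of such a solution is constant as soon as it stays uniformly above $u$ on one horizontal hyperplane. We obtain no new classification of stable solutions.

Here is the idea. Instead of the difference $v-u$, consider the largest number $r(t)$ such that
\[
u(x',t)\le v(x'+\zeta)\qquad\mbox{for all }x'\in\R^{d-1},\ |\zeta|\le r(t).
\]
This function is positive by \eqref{gap}, and it tends to zero unless $v$ is constant. Translates of $v$ are exact solutions, so comparing $u$ with them requires no linearization of $f$. For $s=1$ one formally gets $r''\le C(r')^2$ where $r$ is small. Then $e^{-Cr}$ is convex and bounded near $+\infty$, so it cannot increase to $1$.

We make this rigorous by the sliding method \cite{BN}, with barriers given by inf-convolutions of variable radius. Barriers of this kind were introduced by Caffarelli \cite{Caf} for free boundary problems. The point here is that the radius depends only on $x_d$, a variable on which $v$ does not depend. The errors are therefore quadratic in the slope of the radius.

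\subsection{Structure of the paper}
Section \ref{sect:ingr} contains the results quoted from the literature and some linear estimates. Proposition \ref{prop} is proved in Section \ref{sect:prop}, and Theorem \ref{thm} in Section \ref{sect:thm}.

\section{Ingredients of the proofs}\label{sect:ingr}
We set $n:=d-1$, write $x=(x',t)\in\R^n\times\R$, and denote balls of $\R^n$ by $B'_r$. As all solutions are bounded, we may assume that $f$ is Lipschitz on $\R$, with constant $L>0$. In this section $C$ and $c$ are positive constants depending only on $d$, $s$, and $L$.

We use two known facts about \eqref{eq}.

\begin{theorem}\label{known}
Let $u\not\equiv0$ be a bounded nonnegative solution of \eqref{eq}, with $f$ locally Lipschitz.

(1) If $s<1$, or if $s=1$ and $f(0)\ge0$, then $u$ is positive and increasing in $x_d$ in $\R^d_+$.

(2) If $u>0$ in $\R^d_+$ and $f(\sup u)=0$, then $u$ depends only on $x_d$.
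\end{theorem}

Part (1) is proved in \cite{Dancer,BCN2,BCN3} for $s=1$ and in \cite{BDGQ1,BGQ} for $s<1$. Part (2) is proved in \cite{BCN1} for $s=1$ and in \cite{BDGQ2} for $s<1$.

Next we record the Harnack inequality in the form we need.

\begin{lemma}\label{lem:harnack}
Let $w\ge0$ be bounded and continuous in $\R^d$, with $|(-\Delta)^sw|\le Lw$ in $\R^d_+$. For every $T>0$ there is $C_T=C(d,s,L,T)$ such that
\begin{equation}\label{harnack}
w(y)\le C_T\,w(x)\qquad\mbox{if }x_d,y_d\ge1\mbox{ and }|x-y|\le T.
\end{equation}
If $s<1$, then also
\begin{equation}\label{tail}
\int_{\R^d}\frac{w(y)}{(1+|x-y|)^{d+2s}}\,dy\le Cw(x)\qquad\mbox{if }x_d\ge1.
\end{equation}
\end{lemma}

\begin{proof}
Estimate \eqref{harnack} is the Harnack inequality for $(-\Delta)^s$ plus a bounded potential (see \cite{BB} for $s<1$), applied along a chain of balls. For \eqref{tail}, test $(-\Delta)^sw\ge-Lw$ with a nonnegative bump function $\xi$ supported in $B_{1/4}(x)$. The function $(-\Delta)^s\xi$ is bounded, and it is at most $-c|x-y|^{-d-2s}$ outside $B_{1/2}(x)$. So the integral in \eqref{tail} is at most $C\sup_{B_{1/2}(x)}w\le Cw(x)$.
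\end{proof}

For $s<1$, $y\in\R^n$, $h>0$, and $r\ge 1$, define
\[
K(y,h):=(|y|^2+h^2)^{-\frac{d+2s}2},\qquad \kappa_r(y):=(r+|y|)^{-n-2s},\qquad\kappa:=\kappa_1.
\]
Then
\begin{equation}\label{kappa}
c\,\kappa_r(y)\le\int_r^\infty K(y,h)\,dh\le C\kappa_r(y),\qquad \kappa*\kappa_r\le C\kappa_r.
\end{equation}
The first two inequalities are immediate. For the last one, if $|y|\le r$ we use $\kappa*\kappa_r\le\|\kappa\|_{L^1}r^{-n-2s}$. If $|y|>r$, one of the two factors in the convolution is evaluated outside $B'_{|y|/2}$, so $\kappa*\kappa_r(y)\le C|y|^{-n-2s}\|\kappa\|_{L^1}$.

For $s=1$ we let $\kappa$ be the characteristic function of $B_1'$.

\begin{lemma}\label{lem:linear}
Let $g$ be bounded and continuous, with $|(-\Delta)^sg|\le L|g|$ in $\R^n$. Then, for every $y\in\R^n$,
\begin{align}
\|g\|_{C^1(B'_{1/2}(y))}&\le C\,(\kappa*|g|)(y)\qquad\mbox{if }s=1,\label{lin1}\\
\|g\|_{C^{0,s}(B'_2(y))}&\le C\,(\kappa*|g|)(y)\qquad\mbox{if }s<1.\label{lin2}
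\end{align}
\end{lemma}

\begin{proof}
Estimate \eqref{lin1} is classical. Let $s<1$, and let $p_\tau$ be the heat kernel of $(-\Delta)^s$. By Kato's inequality $(-\Delta)^s|g|\le L|g|$, so $e^{L\tau}p_\tau*|g|$ is nondecreasing in $\tau$. Thus $|g|\le e^Lp_1*|g|\le C\kappa*|g|$. Hence both $g$ and $(-\Delta)^sg$ are bounded in $B'_4(y)$ by $C(\kappa*|g|)(y)$. Now \eqref{lin2} follows from the interior $C^{0,\beta}$ estimate, valid for $\beta<2s$, in \cite[Corollary 2.5]{RS}.
\end{proof}

By interior regularity, the limit $v$ in \eqref{limit} solves $(-\Delta)^sv=f(v)$ in $\R^n$, and $\nabla v$ is bounded and H\"older continuous. Lemma \ref{lem:linear} applies to the differences $v(\cdot+\zeta)-v$. Passing to the limit in difference quotients, its conclusions also hold for the partial derivatives of $v$.

\section{Proof of Proposition \ref{prop}}\label{sect:prop}
Set $\delta(x):=v(x')-u(x)$. This function is nonnegative and nonincreasing in $t$, and it satisfies the hypotheses of Lemma \ref{lem:harnack}. If $\delta$ vanishes somewhere, then $\delta(\cdot,1)\equiv0$ by monotonicity and \eqref{harnack}, and $v$ is constant by \eqref{gap}. So we assume that $\delta>0$ in $\R^d$.

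In this section $C$, $c$, and $\lambda_0$ depend only on $d$, $s$, $L$, and $C_0$. In particular, \emph{they do not depend on the parameters $H$, $\lambda$, $\eps$ introduced below}.

\step{1} \emph{The barriers.} Given $H\ge4$ and $\lambda\in[0,1/4]$, define
\[
\eta(t):=\min\Big\{4,\Big(1-\frac tH\Big)_+^2\Big\},\qquad
\Phi_\lambda(x):=\min_{|\zeta|\le\lambda\eta(t)}v(x'+\zeta)-u(x),
\]
and $\mu(\lambda):=\inf_{\R^d}\Phi_\lambda/\delta$. We claim that, for a small $\lambda_0\in(0,1/4]$,
\begin{equation}\label{goal}
\mu(\lambda)\ne0\qquad\mbox{for all }\lambda\in(0,\lambda_0]\mbox{ and }H\ge4.
\end{equation}

Let us see first that \eqref{goal} implies the proposition. By \eqref{gap}, \eqref{harnack}, and the monotonicity of $\delta$, for every $T\ge1$ we have
\begin{equation}\label{gapT}
\sup_{B_1'(x')}|\nabla v|\le C(T)\,\delta(x',t)\qquad\mbox{if }t\le T.
\end{equation}
Also, $\Phi_\lambda=\delta$ for $t\ge H$. Using \eqref{gapT} with $T=H$, we see that $\mu$ is finite and Lipschitz on $[0,1/4]$. Since $\mu(0)=1$, \eqref{goal} gives $\Phi_{\lambda_0}\ge0$. Letting $H\to\infty$, we find
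\[
u(x',t)\le v(x'+\zeta)\qquad\mbox{for all }x\in\R^d,\ |\zeta|<\lambda_0.
\]
Letting now $t\to\infty$, we obtain $v(x')\le v(x'+\zeta)$ for all $x'$ and all $|\zeta|<\lambda_0$. Hence $v$ is constant.

In the remaining steps we assume that $\mu(\lambda)=0$ for some $\lambda\in(0,\lambda_0]$ and $H\ge4$, and we reach a contradiction.

\step{2} \emph{An approximate contact point.} Write $\Phi=\Phi_\lambda\ge0$. By \eqref{gapT} with $T=3$, if $\lambda_0$ is small then $\Phi\ge\delta/2$ for $t\le3$. Therefore
\begin{equation}\label{where}
\Phi(x)<\tfrac12\delta(x)\quad\Longrightarrow\quad 3<t<H.
\end{equation}

Given $\eps\in(0,1/2)$, choose $x_\eps$ with $\Phi(x_\eps)<\eps\delta(x_\eps)$. Fix $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi(0)=1$. The continuous function $\Phi-\eps\delta(x_\eps)\chi(\cdot-x_\eps)$ is negative at $x_\eps$ and nonnegative outside $B_1(x_\eps)$. So it attains a negative minimum at some $\bar x=(\bar x',\bar t)\in B_1(x_\eps)$. Set
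\[
D:=\delta(\bar x),\qquad
\vartheta(x):=\Phi(\bar x)+\eps\delta(x_\eps)\big(\chi(x-x_\eps)-\chi(\bar x-x_\eps)\big).
\]
By \eqref{where} and \eqref{harnack} we have $\delta(x_\eps)\le CD$. Thus $0\le\Phi(\bar x)\le C\eps D$, and
\begin{equation}\label{touch}
\Phi\ge\vartheta\ \mbox{ in }\R^d,\qquad\Phi(\bar x)=\vartheta(\bar x),\qquad\|\vartheta\|_{C^2(\R^d)}\le C\eps D.
\end{equation}
For small $\eps$ we have $\Phi(\bar x)<D/2$, so $3<\bar t<H$. Let $\rho:=\lambda\eta(\bar t)\in(0,\lambda]$, and choose $z\in\R^n$ with $|z|\le1$ such that $\bar y:=\bar x'+\rho z$ satisfies $\Phi(\bar x)=v(\bar y)-u(\bar x)$. Then
\begin{equation}\label{drop}
v(\bar x')-v(\bar y)\ge\tfrac12D,\qquad |f(v(\bar y))-f(u(\bar x))|\le C\eps D.
\end{equation}

\step{3} \emph{The case $s=1$.} Let $|\zeta|\le\rho$ and $x'\in B_3'(\bar x')$. Since $\Phi\ge0$, \eqref{harnack} gives
\[
v(x')-v(x'+\zeta)\le\delta(x',\bar t)\le CD.
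\]
Applying this also to the pair $(x'+\zeta,-\zeta)$, we get $|v(\cdot+\zeta)-v|\le CD$ in $B_2'(\bar x')$. By \eqref{lin1}, $|\nabla v(\cdot+\zeta)-\nabla v|\le CD$ in $B_1'(\bar x')$. Integrating along a segment, we deduce that
\begin{equation}\label{taylor}
|v(x'+\zeta)-v(x')-\nabla v(x')\cdot\zeta|\le C\rho D\qquad\mbox{for }x'\in B'_1(\bar x'),\ |\zeta|\le\rho.
\end{equation}

This has two consequences. First, $|\nabla v|\le CD/\rho$ in $B_1'(\bar x')$, so \eqref{lin1} applied to $\nabla v$ yields
\begin{equation}\label{hess}
|\nabla^2v(\bar y)|\le CD/\rho.
\end{equation}
Second, taking $x'=\bar y$ and $\zeta=-\rho z$ in \eqref{taylor} and using \eqref{drop}, for $\lambda_0$ small we get
\begin{equation}\label{slope}
-\nabla v(\bar y)\cdot z\ge\frac1\rho\Big(\frac D2-C\rho D\Big)\ge\frac D{4\rho}.
\end{equation}

By \eqref{touch}, the function $v(x'+\lambda\eta(t)z)-u(x)-\vartheta(x)$ is nonnegative and vanishes at $\bar x$. Hence its Laplacian at $\bar x$ is nonnegative. Since $|\eta'(\bar t)|\le2/H$ and $\eta''(\bar t)=2/H^2$, from \eqref{drop}, \eqref{hess}, and \eqref{slope} we obtain
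\begin{align*}
0&\le f(u(\bar x))-f(v(\bar y))-\Delta\vartheta(\bar x)
+\lambda^2\eta'(\bar t)^2\,\nabla^2v(\bar y)z\cdot z+\lambda\eta''(\bar t)\,\nabla v(\bar y)\cdot z\\
&\le C\eps D+\frac{\lambda D}{\rho H^2}\Big(C\lambda-\frac12\Big).
\end{align*}
If $\lambda_0$ is small, then, as $\rho\le\lambda$, the last line is at most $C\eps D-D/(4H^2)$. This is negative for small $\eps$, a contradiction.

\step{4} \emph{The case $s<1$: pairing the heights $\bar t\pm h$.} Consider
\[
\psi(x):=v(x'+\rho z)-u(x)-\vartheta(x).
\]
By \eqref{touch} and \eqref{drop}, $\psi(\bar x)=0$ and $|(-\Delta)^s\psi(\bar x)|\le C\eps D$. We write $(-\Delta)^s\psi(\bar x)$ as an absolutely convergent integral of second differences, and use that $K$ is even in $y$. This gives
\begin{equation}\label{upper}
\int_0^\infty I(h)\,dh\le C\eps D,
\end{equation}
where
\[
I(h):=\int_{\R^n}\big[\psi(\bar x'+y,\bar t+h)+\psi(\bar x'+y,\bar t-h)\big]K(y,h)\,dy.
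\]

To bound $I$ from below, set
\[
a=a(h):=\lambda\min\{h/H,1\}^2,\qquad b=b(h):=\rho-\lambda\eta(\bar t+h).
\]
We have $0\le b\le\rho$, and $b\le\lambda|\eta'(\bar t)|h\le2\lambda h/H$ by the convexity of $\eta$ on $[0,\infty)$. Hence
\begin{equation}\label{ab}
b\le\min\{h,1/4\},\qquad b^2\le4\lambda a,\qquad\rho+b+a\le\lambda\eta(\bar t-h).
\end{equation}
The last inequality holds because $\rho+b+a\le3\lambda$ and
\[
\lambda\Big(1-\frac{\bar t-h}H\Big)^2=\rho+\lambda|\eta'(\bar t)|h+\frac{\lambda h^2}{H^2}.
\]

By \eqref{touch}, $\psi(x)\ge v(x'+\rho z)-v(x'+\zeta)$ whenever $|\zeta|\le\lambda\eta(t)$. At height $\bar t+h$ we use this with $\zeta=(\rho-b)z$. At height $\bar t-h$ we use it with $\zeta=(\rho+b)z+\zeta'$, for all $|\zeta'|\le a$. Setting
\[
w(y):=v(\bar y+y),\qquad\omega_a(y):=w(y)-\min_{|\zeta'|\le a}w(y+\zeta')\ge0,
\]
we arrive at
\begin{equation}\label{lower}
I(h)\ge\int_{\R^n}\omega_a(y+bz)K(y,h)\,dy-E(h),
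\end{equation}
where
\[
E(h):=\int_{\R^n}\big[w(y+bz)+w(y-bz)-2w(y)\big]K(y,h)\,dy.
\]

\step{5} \emph{The case $s<1$: conclusion.} Define
\[
G:=\kappa*|\nabla w|,\qquad\Theta(y):=\int_1^\infty a(h)K(y,h)\,dh,\qquad A:=\int_{\R^n}|\nabla w|\,\Theta\,dy<\infty.
\]
Since $a$ is nondecreasing, $\Theta$ is a superposition, with nonnegative weights, of the functions $\int_r^\infty K(\cdot,h)\,dh$ with $r\ge1$. Hence \eqref{kappa} gives $\kappa*\Theta\le C\Theta$ and $\Theta\ge c\,a(1)\kappa$. Therefore
\begin{equation}\label{GA}
\int_{\R^n}G\,\Theta\,dy\le CA,\qquad\frac\lambda{H^2}\,G(0)\le CA.
\end{equation}

We begin with the first term in \eqref{lower}. By \eqref{lin2} applied to $\nabla w$,
\[
\omega_a(y)\ge a|\nabla w(y)|-Ca^{1+s}G(y).
\]
Also, $K(y-bz,h)\ge cK(y,h)$ because $b\le h$. As $\omega_a\ge0$ and $a\le\lambda$, it follows from \eqref{GA} that
\begin{equation}\label{gain}
\int_0^\infty\!\!\int_{\R^n}\omega_a(y+bz)K(y,h)\,dy\,dh
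\ge c\int_1^\infty\!\!\int_{\R^n}\omega_a(y)K(y,h)\,dy\,dh\ge(c-C\lambda^s)A.
\end{equation}

Next, $E(h)$ is a second difference of $k_h:=w*K(\cdot,h)$. Thus, by \eqref{ab},
\[
|E(h)|\le4\lambda a(h)\sup_{|\xi|\le b}|\nabla^2k_h(\xi)|.
\]
Since $\nabla_yK(\cdot,h)$ has zero integral, we have
\[
\nabla^2k_h(\xi)=\int\nabla w(\xi-y)\otimes\nabla_yK(y,h)\,dy
=\int\big(\nabla w(\xi-y)-\nabla w(\xi)\big)\otimes\nabla_yK(y,h)\,dy,
\]
and moreover $|\nabla_yK(y,h)|\le C(|y|+h)^{-1}K(y,h)$.

If $h\ge1$, the first formula gives $|\nabla^2k_h(\xi)|\le C\int|\nabla w|\,K(\cdot,h)$ for $|\xi|\le b$. Hence $\int_1^\infty|E|\le C\lambda A$.

If $h<1$ we use the second formula. By \eqref{lin2}, the region $|y|\le1$ contributes at most
\[
CG(0)\int_{\R^n}\frac{|y|^s\,dy}{(|y|+h)^{n+2+2s}}\le CG(0)\,h^{-2-s},
\]
and the region $|y|>1$ contributes at most $CG(0)$. Since $a(h)=\lambda h^2/H^2$ in this range, \eqref{GA} yields
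\[
\int_0^1|E(h)|\,dh\le\frac{C\lambda^2}{H^2}\,G(0)\int_0^1h^{-s}\,dh\le C\lambda A.
\]

Combining these two bounds with \eqref{upper}, \eqref{lower}, and \eqref{gain}, we obtain $A\le C\eps D$, provided $\lambda_0$ is small. On the other hand, by \eqref{drop}, \eqref{lin2}, and \eqref{GA},
\[
\tfrac12D\le w(-\rho z)-w(0)\le C\lambda G(0)\le CH^2A\le CH^2\eps D.
\]
This is false for small $\eps$. Hence \eqref{goal} holds, and the proposition is proved.\qed

\section{Proof of Theorem \ref{thm}}\label{sect:thm}
We first deal with monotonicity in the case not covered by Theorem \ref{known}(1). The obstruction to the method of moving planes is a periodic 1D solution, as in \cite{FaS,CEG}. For $C^1$ nonlinearities, results of this type are due to Cort\'azar, Elgueta, and Garc\'ia-Meli\'an \cite{CEG}. We include a complete proof for Lipschitz $f$. Step 3 below is a doubling argument in the spirit of \cite{PQS}.

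\begin{lemma}\label{lem:mono}
Let $s=1$ and $f(0)<0$, and let $u$ be a bounded nonnegative solution of \eqref{eq}. Then either $u$ is positive and increasing in $x_d$ in $\R^d_+$, or $u$ is a periodic function of $x_d$ in $\R^d_+$ which vanishes somewhere in $\R^d_+$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $u$. By elliptic regularity, $u$ is bounded in $C^{2,1/2}$ up to the boundary. For $\lambda>0$ let
\[
\Sigma_\lambda:=\{0<t<\lambda\},\qquad\psi_\lambda(x',t):=u(x',2\lambda-t)-u(x',t).
\]
Then $|\Delta\psi_\lambda|\le L|\psi_\lambda|$ in $\Sigma_\lambda$ and $\psi_\lambda\ge0$ on $\partial\Sigma_\lambda$. By the maximum principle for bounded functions in thin slabs, $\psi_\lambda\ge0$ in $\Sigma_\lambda$ for small $\lambda$. Let $\ell>0$ be the supremum of the numbers $\lambda$ such that $\psi_{\lambda'}\ge0$ in $\Sigma_{\lambda'}$ for all $\lambda'\le\lambda$.

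If $\ell=\infty$, then $u$ is nondecreasing in $t$. Since $u\not\equiv0$, the strong maximum principle for $u(x',t+\tau)-u(x',t)$ shows that $u$ is increasing, hence positive.

Assume from now on that $\ell<\infty$. Then $\psi:=\psi_\ell\ge0$ in $\Sigma_\ell$, and $\partial_tu\ge0$ in $\overline{\Sigma_\ell}$. Set $m(x'):=\psi(x',\ell/2)$. We have $\inf m=0$. Otherwise, by the Harnack inequality, $\psi$ would be bounded away from zero in each slab $\{\tau\le t\le\ell-\tau\}$. For $\lambda$ slightly larger than $\ell$ we would get $\psi_\lambda\ge0$ in such a slab by uniform continuity, and then in the two remaining thin slabs by the maximum principle. This contradicts the definition of $\ell$.

\step{1} \emph{The periodic profile.} Let $u_0$ solve $-u_0''=f(u_0)$ with $u_0(0)=u_0'(0)=0$. We claim that
\begin{equation}\label{conv}
m(x_k')\to0\quad\Longrightarrow\quad u(x_k'+x',t)\to u_0(t)\ \mbox{ in }C^2_{\rm loc}\big(\overline{\R^d_+}\big).
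\end{equation}
Indeed, by the strong maximum principle, any limit $\tilde u\ge0$ of these translates is symmetric about $\{t=\ell\}$ in $\Sigma_{2\ell}$. So $\tilde u$ vanishes on $\{t=2\ell\}$, and so does its gradient, because $\tilde u\ge0$. By symmetry, $\tilde u$ has zero Cauchy data on $\{t=0\}$. Unique continuation for $\tilde u-u_0$ gives $\tilde u=u_0$.

In particular $u_0$ is $2\ell$-periodic, symmetric about $\ell$, and nondecreasing on $[0,\ell]$. If $m$ vanishes at a point, then $u=u_0$ by \eqref{conv} and we are done. We assume that $m>0$ and seek a contradiction.

Put $\theta:=u_0'$ and $q:=f'(u_0)$. As $u_0$ is not constant, $\theta$ has no double zeros, by uniqueness for the ODE. Hence $q\in L^\infty$ is defined almost everywhere, and
\begin{equation}\label{theta}
\theta''+q\theta=0,\qquad\theta>0\ \mbox{ in }(0,\ell),\qquad\theta(0)=\theta(\ell)=0,\qquad\theta'(0)>0>\theta'(\ell).
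\end{equation}

Although $f$ is only Lipschitz, we can linearize around $u_0$. If $w_k\to u_0$ in $C^1_{\rm loc}(\Sigma_{2\ell})$, then $\partial_tw_k$ stays away from zero on compact subsets of $\Sigma_{2\ell}\setminus\{t=\ell\}$. Changing variables and approximating $f'$ in $L^1$ by continuous functions, we get $f'(w_k)\to q$ in $L^1_{\rm loc}$. So, for two such sequences, $f(w_k)-f(\tilde w_k)=q_k(w_k-\tilde w_k)$, where
\begin{equation}\label{qk}
q_k:=\int_0^1f'\big(\tau w_k+(1-\tau)\tilde w_k\big)\,d\tau\to q\ \mbox{ in }L^1_{\rm loc},\qquad|q_k|\le L.
\end{equation}

\step{2} \emph{The function $m$ varies slowly.} We show that for every $\gamma>0$ there is $c_\gamma>0$ such that
\begin{equation}\label{slow}
m(y')\ge c_\gamma\,e^{-\gamma|x'-y'|}\,m(x')\qquad\mbox{for all }x',y'\in\R^n.
\end{equation}

Suppose that $m(x_k')\to0$. By the Harnack inequality and \eqref{qk}, a subsequence of $\psi(x_k'+x',t)/m(x_k')$ converges locally uniformly in $\Sigma_\ell$ to a positive solution $\Psi$ of $\Delta\Psi+q\Psi=0$ with $\Psi(0,\ell/2)=1$. The Harnack inequality and Hopf's barrier give $\Psi\ge c\,\theta(t)$ for $|x'|\le1$, with $c$ independent of the sequence.

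In $(B'_R\setminus\overline{B_1'})\times(0,\ell)$ the function $c(|x'|^{-d}-R^{-d})\theta(t)$ is a subsolution of the same equation. The maximum principle holds in this bounded domain, since by \eqref{theta} the first Dirichlet eigenvalue of $-\Delta-q$ there is positive. Comparing, and letting $R\to\infty$, we get $\Psi\ge c|x'|^{-d}\theta(t)$ for $|x'|\ge1$.

Hence there is $c_0\in(0,1)$ with the following property: for each $R\ge1$ there is $m_R>0$ such that
\[
m(x')\le m_R,\quad|y'-x'|\le R\quad\Longrightarrow\quad m(y')\ge c_0R^{-d}m(x').
\]
If instead $m(x')>m_R$ and $|y'-x'|\le R$, then $m(y')\ge c(R)>0$ by the Harnack inequality. Now join two arbitrary points by steps of length at most $R$. Since $m$ is bounded, we obtain \eqref{slow} with $\gamma=R^{-1}\log(R^d/c_0)$, which is arbitrarily small for large $R$.

\step{3} \emph{A bounded solution of the linearized equation.} Let
\[
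M(x'):=m(x')+\max_{0\le t\le\ell}|u(x',t)-u_0(t)|.
\]
We claim that for every integer $k\ge1$ there is $x_k'$ such that
\begin{equation}\label{doubling}
M(x_k')\le1/k,\qquad M\le2M(x_k')\ \mbox{ in }B_k'(x_k').
\end{equation}
Suppose this fails for some $k$, and take any $x'$ with $m(x')<1$. As long as $M\le1/k$, we can double $M$ by moving a distance at most $k$. After $N\le1+\log_2(1/m(x'))$ moves we reach a point $y'$ with $M(y')>1/k$. By \eqref{conv}, $m(y')\ge c(k)>0$. Then \eqref{slow} with $\gamma=(\log2)/(2k)$ gives
\[
m(x')\ge c_\gamma\,2^{-N/2}m(y')\ge c'(k)\,m(x')^{1/2}.
\]
This contradicts $\inf m=0$, and the claim follows.

Set $\varphi_k(x',t):=\big(u(x_k'+x',t)-u_0(t)\big)/M(x_k')$. By \eqref{doubling}, $|\varphi_k|\le2$ in $B_k'\times[0,\ell]$. Since $\psi\ge0$ vanishes on $\{t=\ell\}$, the Harnack inequality up to the boundary (see \cite{BCN2}) gives $\psi(x',t)\le Cm(x')$ for $\ell/4\le t\le\ell$. By the symmetry of $u_0$, it follows that $|\varphi_k|\le C$ in $B_k'\times[0,7\ell/4]$.

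Using \eqref{conv} and \eqref{qk}, a subsequence converges in $C^1_{\rm loc}(\R^n\times[0,7\ell/4))$ to a bounded solution $\varphi$ of $\Delta\varphi+q\varphi=0$. It is nontrivial, because
\[
\varphi(0,3\ell/2)-\varphi(0,\ell/2)+\max_{0\le t\le\ell}|\varphi(0,t)|=1.
\]
Moreover, since $\partial_tu\ge0=u_0'$ at $t=0$ and at $t=\ell$,
\begin{equation}\label{signs}
\varphi(\cdot,0)=0,\qquad\partial_t\varphi(\cdot,0)\ge0,\qquad\partial_t\varphi(\cdot,\ell)\ge0.
\end{equation}

\step{4} \emph{No such solution exists.} For $\xi\in\R^n$, let $Y(t,\xi)$ solve
\[
\partial_t^2Y+(q-|\xi|^2)Y=0,\qquad Y(\ell,\xi)=1,\qquad\partial_tY(\ell,\xi)=0.
\]
It is smooth and even in $\xi$. The Wronskian of $Y(\cdot,0)$ and $\theta$ is constant, so \eqref{theta} gives $Y(0,0)=\theta'(\ell)/\theta'(0)<0$. Fix an even function $\beta\in C_c^\infty(\R^n)$ equal to $1$ on $B_1'$. Let $J_t$ be the real Schwartz function with Fourier transform $\beta\,Y(t,\cdot)$, so that $\int J_0=Y(0,0)$.

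Let $\sigma\not\equiv0$ be a real Schwartz function with Fourier transform supported in $B'_{1/2}$, and set
\[
P:=\sigma^2*(1+|\cdot|^2)^{-\frac{n+1}2},\qquad p:=P(\cdot/R),\qquad R\ge1.
\]
Then $P$ is comparable to $(1+|x'|)^{-n-1}$ and $|\nabla P|\le CP$. Also, $\hat p$ is supported in $\overline{B_1'}$. Therefore $Z(\cdot,t):=J_t*p$ satisfies
\[
\Delta Z+qZ=0\ \mbox{ in }\Sigma_\ell,\qquad Z(\cdot,\ell)=p>0,\qquad\partial_tZ(\cdot,\ell)=0,
\]
and $Z$, $\nabla Z$ are integrable in $\Sigma_\ell$. Since $|p(x'-y)-p(x')|\le CR^{-1}(1+|y|)^{n+2}p(x')$, for $R$ large we have
\[
Z(\cdot,0)\le\big(Y(0,0)+C/R\big)\,p<0.
\]

As $\varphi$ and $\nabla\varphi$ are bounded in $\Sigma_\ell$, Green's identity gives
\[
\int_{\R^n}\partial_t\varphi(x',\ell)\,p(x')\,dx'=\int_{\R^n}\partial_t\varphi(x',0)\,Z(x',0)\,dx'.
\]
By \eqref{signs}, this forces $\partial_t\varphi(\cdot,0)\equiv0$. So $\varphi$ has zero Cauchy data on $\{t=0\}$, and $\varphi\equiv0$ by unique continuation. This contradicts Step 3.
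\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
By Theorem \ref{known}(1) and Lemma \ref{lem:mono}, if $u$ is not positive in $\R^d_+$ then it is zero or periodic in $x_d$, and it depends only on $x_d$. In the remaining case $u$ is positive and increasing in $x_d$. Let $v>0$ be the limit \eqref{limit}, and set
\[
\delta:=v-u,\qquad V:=\kappa*v.
\]
We verify \eqref{gap} by showing that $|\nabla v|\le CV\le C\delta(\cdot,1)$.

\step{1} We prove that $V\le C\delta(\cdot,1)$. This is where the Dirichlet condition enters, through the identity $\delta=v$ in $\{t\le0\}$.

If $s<1$, restrict the integral in \eqref{tail} to $\{t<0\}$ and integrate in $t$. This gives $V(x')\le C\delta(x',1)$.

If $s=1$, then $\delta$ is a bounded supersolution of $-\Delta+L$ in $\R^d_+$ with boundary values $v$. So $\delta(\cdot,1)\ge\mathcal P*v$, where $\mathcal P$ is the Poisson kernel of $-\Delta+L$ at height $1$. Since $\mathcal P$ is positive and continuous, $\mathcal P\ge c\kappa$, and the bound follows.

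\step{2} We prove that $|\nabla v|\le CV$. Test the equation for $v$ with a bump function of unit mass supported in $B_1'(x')$. Since $|f(v)-f(0)|\le Lv$, we get $|f(0)|\le CV(x')$. The function $g:=v+|f(0)|/L$ satisfies $|(-\Delta)^sg|\le Lg$ and $\kappa*g\le CV$. If $s=1$, we conclude by \eqref{lin1}.

If $s<1$, apply \eqref{lin2} to $g$ and to $\nabla v$. With $G:=\kappa*|\nabla v|$, we get
\[
\sup_{B_1'(x')}v\le CV(x'),\qquad\|\nabla v\|_{C^{0,s}(B_1'(x'))}\le CG(x').
\]
By interpolation, $|\nabla v|\le Cr^{-1}V+Cr^sG$ for all $r\in(0,1)$. Convolving with $\kappa$ and using \eqref{kappa}, we find $G\le Cr^{-1}V+Cr^sG$. As $G$ is finite, a small choice of $r$ gives $|\nabla v|\le CG\le CV$.

\step{3} By Steps 1 and 2, \eqref{gap} holds. Proposition \ref{prop} shows that $v$ is constant, so $v\equiv\sup u$. The equation for $v$ then gives $f(\sup u)=0$, and $u$ depends only on $x_d$ by Theorem \ref{known}(2).
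\end{proof}

Corollary \ref{cor} follows at once.

\end{document}
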